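# Nash-Williams' conjecture on Hamiltonian degree sequences of digraphs is false, but holds up to $O(\sqrt n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1975 Nash-Williams conjectured a digraph analogue of Chvátal's degree sequence theorem for Hamilton cycles. We disprove it for every order $n\ge 8$. Our examples contain two vertices that lie on no common cycle, and further examples have strong connectivity $\lfloor n/2\rfloor-5$. We then prove that the conjecture becomes true when an error term $O(\sqrt n)$ is added to its degree conditions. The best previous error term was $O(n^{26/27})$.

## 1. Introduction

Digraphs have no loops or parallel arcs, but may have cycles of length two. Paths and cycles are directed. For a digraph on $n$ vertices, let $d_1^+\le\dots\le d_n^+$ and $d_1^-\le\dots\le d_n^-$ be its outdegree and indegree sequences, sorted separately.

The theorems of Dirac and Ore have directed versions, due to Ghouila-Houri [5] and Woodall [13]. Zhang, Zhang and Wen [14] determined the extremal digraphs for Woodall's theorem. For graphs, the definitive degree sequence condition is Chvátal's [3]. Nash-Williams [9] proposed the following directed version; see also the survey [6].

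**Conjecture (Nash-Williams, 1975).** Let $D$ be a strongly connected digraph on $n\ge3$ vertices. Suppose that for all $1\le i<n/2$,

- (i) $d_i^+\ge i+1$ or $d^-_{n-i}\ge n-i$, and
- (ii) $d_i^-\ge i+1$ or $d^+_{n-i}\ge n-i$.

Then $D$ is Hamiltonian.

It was also open whether these hypotheses force every two vertices to lie on a common cycle; see Bermond and Thomassen [1] and the discussion in [2, 7].

### Previous results

For an integer $1\le K\le n/2$, say that $D$ satisfies $(\mathrm N_K)$ if for all $1\le i<n/2$,

$$
\big(d_i^+\ge i+K\ \text{ or }\ d^-_{n-i-K}\ge n-i\big)\quad\text{and}\quad\big(d_i^-\ge i+K\ \text{ or }\ d^+_{n-i-K}\ge n-i\big).
$$

Kühn, Osthus and Treglown [7] proved that $(\mathrm N_K)$ implies Hamiltonicity when $K=\eta n$, for fixed $\eta>0$ and large $n$. In that range, Christofides, Keevash, Kühn and Osthus [2] showed that $i+K$ can be replaced by $\min\{i+K,n/2\}$. Lo and Patel [8] proved that $(\mathrm N_K)$ suffices when $K\ge 2^{91/27}n^{26/27}$. To our knowledge this was the smallest known error term.

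### New results

**Theorem 1.** For every $n\ge8$ there is a strongly connected digraph on $n$ vertices that satisfies (i) and (ii) and has two vertices lying on no common cycle. It satisfies (i) and (ii) even when $i+1$ is replaced by $i+\lfloor n/4\rfloor-1$.

This disproves the conjecture and answers the question about pairs of vertices negatively. It also shows that the shift by $K$ in the subscripts of $(\mathrm N_K)$ cannot be omitted, even when $K$ is linear in $n$.

Higher connectivity does not rescue the conjecture.

**Theorem 2.** For all integers $n,k$ with $1\le k\le n/2-5$, there is a strongly $k$-connected non-Hamiltonian digraph on $n$ vertices satisfying (i) and (ii).

The range of $k$ is optimal up to an additive constant, since strong connectivity at least $n/2$ implies Hamiltonicity by [5].

Our positive result lowers the error term from $n^{26/27}$ to $n^{1/2}$.

**Theorem 3.** There is an absolute constant $C$ such that, whenever $C\sqrt n\le K\le n/2$, every digraph on $n$ vertices satisfying $(\mathrm N_K)$ is Hamiltonian.

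In particular, for such $K$ the Pósa-type condition $d_i^+,d_i^-\ge i+K$ for all $i<n/2$ forces a Hamilton cycle.

The proof of Theorem 3 uses neither the regularity lemma nor robust expansion. Its main tool is a greedy construction of disjoint paths that controls their first and last vertices simultaneously (Lemma 4). The construction is modelled on stable matchings [4]. The final assembly uses the reservoir and absorption ideas of Rödl, Ruciński and Szemerédi [10]. The only external result needed is Spencer's discrepancy theorem [11].

## 2. The counterexamples

### Proof of Theorem 1

The construction uses a long path that cannot be bypassed, in the spirit of Thomassen's extremal examples for Ghouila-Houri's theorem [12].

Put $\ell=\lfloor n/4\rfloor\ge2$ and $r=n-2\ell-1$. The vertex set is the disjoint union
$$R\cup Z\cup\{v_0,v_1,\dots,v_\ell\},\qquad |R|=r,\quad |Z|=\ell .$$
The arcs are as follows.

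| Vertex | Outneighbours |
|---|---|
| each vertex of $R\cup\{v_1\}$ | all other vertices |
| $v_0$ | $v_1,\dots,v_\ell$ |
| $v_i$, for $2\le i\le\ell$ | $v_{i-1}$, all $v_j$ with $j>i$, and all of $Z$ |
| each $z\in Z$ | $v_\ell$ and all of $Z\setminus\{z\}$ |

Every vertex can reach $v_1$, and $v_1$ sends an arc to every other vertex. So the digraph is strongly connected.

*Degrees.* Each vertex of $R$ has indegree $r$. For $0\le j<\ell$, the inneighbourhood of $v_j$ is $R\cup\{v_0,\dots,v_{j-1}\}\cup\{v_{j+1}\}$, of size $r+j+1$. Each vertex of $Z$ receives an arc from every other vertex except $v_0$, and $v_\ell$ has indegree $n-1$. The indegree sequence is therefore
$$\underbrace{r,\dots,r}_{r},\ r+1,\ r+2,\ \dots,\ r+\ell,\ \underbrace{n-2,\dots,n-2}_{\ell},\ n-1 .$$
Thus $d_j^-\ge j$ for all $j\le n-2$, and the second alternative of (i) holds for all $i\ge2$. For $i=1$ the first alternative holds in its strengthened form, since $d_1^+=\ell$.

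There are $r+1\ge n/2$ vertices of outdegree $n-1$. Hence $d^+_{n-i}=n-1$ for all $i<n/2$, and the second alternative of (ii) always holds.

*No cycle contains both $v_0$ and a vertex $z\in Z$.* For $1\le j\le \ell$, every arc leaving the set $Z\cup\{v_{j+1},\dots,v_\ell\}$ enters $v_j$. So every path from $z$ to $v_0$ contains all of $v_1,\dots,v_\ell$. These are all the outneighbours of $v_0$, so such a path cannot be completed to a cycle. ∎

For $n=8$ the sequences are
$$d^+=(2,2,2,3,7,7,7,7),\qquad d^-=(3,3,3,4,5,6,6,7).$$

Kühn, Osthus and Treglown [7, Section 2] conjectured a variant that would have characterized the degree sequences forcing Hamiltonicity. It replaces strong connectivity by the condition that $d^+_{n/2}\ge n/2$ or $d^-_{n/2}\ge n/2$ when $n$ is even. Our examples have $d^-_{n/2}\ge n/2$ for even $n$, so they disprove this variant too.

### Proof of Theorem 2

Take disjoint sets $R,U,I$ with $|U|=|I|=k$ and $|R|=n-2k-5$, and five further vertices $v_0,v_1,v_2,z_1,z_2$. Fix $p\in I$. The arcs are:

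- all arcs with tail in $R\cup U$ or head in $U$;
- all arcs from vertices outside $I$ to $p$;
- $v_0v_1,\ v_1v_0,\ v_2v_1,\ z_1z_2,\ z_2z_1$, and the four arcs from $\{v_1,v_2\}$ to $\{z_1,z_2\}$.

The $k$ vertices of $U$ are joined in both directions to all other vertices, so the digraph is strongly $k$-connected.

Put $b=|R\cup U|=n-k-5\ge n/2$. The vertices of $R\cup U$ have outdegree $n-1$, which gives (ii). The indegrees are:

| Vertices | $R$ | $(I\setminus\{p\})\cup\{v_2\}$ | $v_0$ | $v_1$ | $z_1,z_2$ | $p$ | $U$ |
|---|---|---|---|---|---|---|---|
| Number | $b-k$ | $k$ | $1$ | $1$ | $2$ | $1$ | $k$ |
| Indegree | $b-1$ | $b$ | $b+1$ | $b+2$ | $b+3$ | $b+5$ | $n-1$ |

So $d_j^-\ge j$ for all $j\le n-1$ except $j=b+4=n-k-1$. This gives (i) for $i\ne k+1$. Every vertex outside $I$ has outdegree at least $k+2$, which gives (i) for $i=k+1$.

Suppose there is a Hamilton cycle. The successors of the vertices of $I$ are exactly the vertices of $U$. The cycle must therefore leave $\{z_1,z_2\}$ by an arc to $p$. It follows that the successor of $v_0$ is $v_1$.

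The $b$ vertices of $R\cup(I\setminus\{p\})\cup\{v_2\}$ have all their inneighbours in $R\cup U$, so their predecessors exhaust $R\cup U$. Hence the predecessor of $v_0$ is also $v_1$, a contradiction. ∎

## 3. A greedy lemma

A *linear forest* in a digraph is a spanning subdigraph whose components are paths, possibly with one vertex. The first and last vertices of these paths are its *starts* and *ends*.

**Lemma 4.** Let $H$ be a digraph on $m\ge1$ vertices, enumerated in two ways as $u_1,\dots,u_m$ and $w_1,\dots,w_m$. Put $L=\lceil\sqrt m\rceil$, and let $s\ge3L+1$ be real. Let $S,T\subseteq V(H)$ satisfy
$$d^+(u_i)\ge i+s\quad(u_i\in S),\qquad d^-(w_j)\ge j+s\quad(w_j\in T).$$
Then $H$ has a linear forest with no end in $S$, no start in $T$, and the following property. Let $p$ be its number of paths, $e(i)$ the number of ends among $u_1,\dots,u_i$, and $f(j)$ the number of starts among $w_1,\dots,w_j$. Then
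$$e(i)+f(j)\le p-s+3L+1\qquad\text{for all integers } i,j\ge0\text{ with } i+j\le m-s. \tag{1}$$

*Proof.* Delete every arc whose tail is outside $S$ and whose head is outside $T$. This preserves the hypotheses.

**The construction.** Begin with the linear forest $F$ that has no arcs. An arc of $H$ outside $F$ is *available* if adding it to $F$ gives a linear forest.

Perform rounds $a=1,\dots,m$. If $u_a$ is not an end at the beginning of round $a$, do nothing. Otherwise let $w$ be the start of its path, and do the following.

1. The vertex $u_a$ gives a *mark* to $w$.
2. If some arc leaving $u_a$ is available, add the available arc $u_aw_b$ with least $b$. Call it *ordinary*.
3. If $w$ has just received its $L$th mark and some arc entering $w$ is available, add one such arc. Call it *special*.

At most $m$ marks are given, so there are at most $m/L\le L$ special arcs.

In the final forest, let $\lambda(i,j)$ be the number of arcs $u_aw_b$ with $a\le i$ and $b\le j$. Let $\mu(i,j)$ be the number with $a>i$ and $b>j$.

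**Claim.** Suppose that one of the following holds:

- $u_aw_b$ is an ordinary arc;
- $u_a\in S$ is an end of the final forest, and $b=m+1$;
- $w_b\in T$ is a start of the final forest, and $a=m+1$.

Then
$$\lambda(a-1,b-1)\ge a+b-m+s-2L-2. \tag{2}$$

In every case $u_a\in S$ or $w_b\in T$.

Suppose first that $u_a\in S$. At the beginning of round $a$, the vertex $u_a$ was an end and no arc $u_aw_j$ with $j<b$ was available. So each outneighbour $w_j$ with $j<b$ was the head of an earlier ordinary arc, the head of a special arc, or the start of the path of $u_a$. Therefore
$$a+s\le d^+(u_a)\le (m-b+1)+\lambda(a-1,b-1)+L+1,$$
which implies (2).

Now suppose that $w_b\in T$. No special arc enters $w_b$, and $w_b$ is a start throughout the rounds before $a$. By the rules of round $i$, each inneighbour $u_i$ of $w_b$ with $i<a$ does one of three things: it is the tail of a special arc, it marks $w_b$, or it is the tail of an ordinary arc $u_iw_j$ with $j<b$.

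At most $L+1$ inneighbours of $w_b$ mark it. Indeed, if $w_b$ receives an $L$th mark, then at step 3 of that round it is a start with no available entering arc. At that moment at most one of its inneighbours is an end, namely the end of its own path. Only that inneighbour can mark it later. Consequently
$$b+s\le d^-(w_b)\le (m-a+1)+\lambda(a-1,b-1)+L+(L+1),$$
which is (2). This proves the claim.

**Ends and starts.** If $u_a\in S$ were an end, then (2) with $b=m+1$ would give $a-1\ge\lambda(a-1,m)\ge a+s-2L-1$. This contradicts $s\ge 3L+1$. In the same way, no start lies in $T$.

**Proof of (1).** Counting the $m-p$ arcs of $F$ by inclusion and exclusion gives
$$m-p=(i-e(i))+(j-f(j))-\lambda(i,j)+\mu(i,j).$$
Thus, for all $0\le i,j\le m$,
$$e(i)+f(j)=p-m+i+j-\lambda(i,j)+\mu(i,j). \tag{3}$$

Let $i+j\le m-s$. If every arc counted by $\mu(i,j)$ is special, then (3) gives $e(i)+f(j)\le p-s+L$.

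Otherwise, among the ordinary arcs $u_aw_b$ with $a>i$ and $b>j$, choose the one with largest $a$. Every arc counted by $\mu(a,b)$ is then special, so $\mu(a,b)\le L$. By (2),
$$\lambda(a,b)=\lambda(a-1,b-1)+1\ge a+b-m+s-2L-1.$$
Applying (3) at $(a,b)$, we obtain
$$e(i)+f(j)\le e(a)+f(b)\le p-s+3L+1. \qquad∎$$

## 4. Proof of Theorem 3

We use the following result.

**Spencer's theorem [11].** There is an absolute constant $c$ with this property. Given at most $N$ subsets of a set of at most $N$ elements, the elements can be coloured red and blue so that, in each subset, the numbers of red and blue elements differ by at most $c\sqrt N$.

Take $C=\max\{3200,\,400c\}$. Let $D$ have vertex set $V$ of size $n$ and satisfy $(\mathrm N_K)$, where $C\sqrt n\le K\le n/2$. Put $h=\lceil\sqrt n\rceil$, so that
$$K\ge1600h.$$
For $W\subseteq V$, write $d_W^\pm(v)=|N^\pm(v)\cap W|$.

### 4.1 Heavy pairs

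We have $d_1^+\ge K$. Otherwise $(\mathrm N_K)$ with $i=1$ gives $K+2$ vertices of indegree $n-1$, and these force $d_1^+\ge K+1$. Similarly $d_1^-\ge K$.

If $i+j=n-K$, then one of $i,j$ is less than $n/2$. So $(\mathrm N_K)$ gives
$$d_i^+\ge i+K\quad\text{or}\quad d_j^-\ge j+K\qquad\text{whenever } i,j\ge1\text{ and } i+j=n-K. \tag{4}$$

Enumerate $V$ as $x_1,\dots,x_n$ and as $y_1,\dots,y_n$, with $d^+(x_i)=d_i^+$ and $d^-(y_j)=d_j^-$. Define
$$S=\{x_i: d_i^+\ge i+K\},\qquad T=\{y_j:d_j^-\ge j+K\},$$
$$X=\{x_i:i>n-K\},\qquad Y=\{y_j:j>n-K\}.$$
Note that $X\cap S=Y\cap T=\emptyset$.

An ordered pair $(x,y)$ of vertices, possibly equal, is *heavy* if
$$d^+(x)+d^-(y)\ge n+K-1.$$

**Lemma 5.** If $x_i\notin S$, $y_j\notin T$ and $i+j>n-K$, then $(x_i,y_j)$ is heavy. In particular, $(x,y)$ is heavy if $x\notin S$ and $y\in Y$, or if $x\in X$ and $y\notin T$.

*Proof.* Set $d_0^+=d_0^-=K$. Both sequences remain nondecreasing. Let $a$ be the largest integer with $0\le a<i$ and $d_a^+\ge a+K$, and put $b=n-K-a-1\ge0$.

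By the choice of $a$, and because $x_i\notin S$, we have $d^+_{a+1}<a+1+K$. Hence $d_b^-\ge b+K$, by (4) if $b\ge1$ and by our convention if $b=0$.

Suppose $j<b$. Then $i'=n-K-j$ satisfies $a<i'<i$. Since $y_j\notin T$, (4) gives $d^+_{i'}\ge i'+K$, contrary to the choice of $a$. So $j\ge b$, and
$$d_i^++d_j^-\ge d_a^++d_b^-\ge a+b+2K=n+K-1. \qquad∎$$

Call a path *admissible* if its start is outside $T$ and its end is outside $S$. Call it *good* if its start is in $Y$ and its end is in $X$. Good paths are admissible. Lemma 5 shows:

$(*)$ If $P$ and $Q$ are admissible and at least one of them is good, then the pair (end of $P$, start of $Q$) is heavy.

### 4.2 Covering a balanced set by few paths

Let $\mathcal A$ consist of all outneighbourhoods, all inneighbourhoods, and all sets $\{x_1,\dots,x_i\}$ and $\{y_1,\dots,y_i\}$ with $1\le i\le n$. Then $|\mathcal A|\le4n$ and $V\in\mathcal A$.

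A set $W\subseteq V$ is *balanced* if, for some $\rho\in\{1/4,1/2\}$,
$$\big||A\cap W|-\rho|A|\big|\le K/100\qquad\text{for all }A\in\mathcal A.$$
If $W$ is balanced and $(x,y)$ is any heavy pair of $D$, then
$$d_W^+(x)+d_W^-(y)-|W|\ge\rho(K-1)-\frac{3K}{100}\ge \frac K5. \tag{5}$$

**Lemma 6.** Every balanced set $W$ can be partitioned into $p$ admissible paths, where $2\le p\le4h$, so that at least half of the paths are good.

*Proof.* A *configuration* consists of:

- a linear forest in $D[W]$ whose paths are admissible;
- $3h$ *reserved* ends lying in $X$, and $3h$ *reserved* starts lying in $Y$;
- a bijection from the remaining ends to the remaining starts, such that every matched pair is heavy.

**Step 1: a configuration exists.** Put $m=|W|$ and $s=K/5$. Note that $m\ge n/4-K/100\ge s$. Let $u_1,\dots,u_m$ and $w_1,\dots,w_m$ be the enumerations of $W$ induced by $(x_i)$ and $(y_j)$.

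If $u_a=x_i$ and $w_b=y_j$, then balance gives
$$a\le\rho i+K/100,\qquad b\le\rho j+K/100. \tag{6}$$
So if $u_a=x_i\in S$, then
$$d_W^+(u_a)\ge\rho(i+K)-K/100\ge a+K/4-K/50\ge a+s.$$
Likewise $d_W^-(w_b)\ge b+s$ if $w_b\in T$.

Apply Lemma 4 to $D[W]$ with the sets $S\cap W$ and $T\cap W$. Since $s\ge6h+1$, we get a linear forest with $p_0$ admissible paths such that
$$e(a)+f(b)\le \ell_0:=p_0-3h\qquad\text{whenever } a,b\ge0\text{ and } a+b\le m-s. \tag{7}$$
Taking $a=b=0$ shows that $\ell_0\ge0$.

Let the ends be $u_{a_1},\dots,u_{a_{p_0}}$ and the starts be $w_{b_1},\dots,w_{b_{p_0}}$, in increasing order of index. Since $e(a_t)=f(b_t)=t$, inequality (7) implies
$$a_t,\,b_t>m-s\quad(t>\ell_0),\qquad a_t+b_{\ell_0+1-t}>m-s\quad(1\le t\le\ell_0).$$

If $u_a=x_i$, $w_b=y_j$ and $a+b>m-s$, then by (6),
$$\rho(i+j)>m-\frac K5-\frac{2K}{100}\ge\rho n-\frac{23K}{100}>\rho(n-K).$$
Hence, by Lemma 5, the pairs $(u_{a_t},w_{b_{\ell_0+1-t}})$ with $1\le t\le\ell_0$ are heavy. The same estimate shows that $a>m-s$ implies $u_a\in X$, and that $b>m-s$ implies $w_b\in Y$. Reserving the last $3h$ ends and the last $3h$ starts gives a configuration.

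**Step 2: reducing the number of paths.** Choose a configuration, with forest $F$, whose number $\ell$ of matched pairs is least. We show that $\ell\le h$.

Suppose that $\ell>h$. For a matched pair $(x,y)$, let $P$ be the path ending at $x$ and $Q$ the path starting at $y$; possibly $P=Q$. The sum of $|V(P)|+|V(Q)|$ over all matched pairs is at most $2n$. So we can fix a matched pair with
$$|V(P)|+|V(Q)|\le 2n/h\le2h.$$

Define a permutation $\sigma$ of $W$ as follows. It sends each vertex that is not an end to its successor in $F$, each matched end to its partner, and the reserved ends bijectively to the reserved starts.

By (5), there are at least $K/5$ vertices $v\in W$ such that both $vy$ and $x\sigma(v)$ are arcs of $D$. Since $K/5>7h$, we can choose one so that $v$ is not a reserved end and neither $v$ nor $\sigma(v)$ lies on $P\cup Q$. There are two cases.

*Case 1: $v\sigma(v)$ is an arc of $F$.* Replace it by $vy$ and $x\sigma(v)$. The deleted arc lay on a path other than $P$ and $Q$, so the result is a linear forest. Its ends are the old ends except $x$, and its starts are the old starts except $y$. Discard the matched pair $(x,y)$.

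*Case 2: $(v,\sigma(v))$ is a matched pair.* The degree sums of $(x,\sigma(v))$ and $(v,y)$ have the same total as those of the heavy pairs $(x,y)$ and $(v,\sigma(v))$. So one of $(x,\sigma(v))$ and $(v,y)$ is heavy. Make it a matched pair in place of the two old ones, and add the other to $F$ as an arc. This arc joins the end of one path to the start of a different path, so the result is a linear forest.

Neither case creates a new end or start, so all paths remain admissible. In both cases we obtain a configuration with $\ell-1$ matched pairs, a contradiction.

Thus $\ell\le h$, and $F$ has $p=3h+\ell$ paths, with $2\le p\le4h$. A path that is not good has an unreserved end or an unreserved start. There are at most $2\ell\le p/2$ such paths. ∎

### 4.3 Building the Hamilton cycle

Apply Spencer's theorem with $N=4n$, first to $\mathcal A$ and then to its restriction to one colour class. This gives a partition $V=V_0\cup V_1\cup V_2$ such that
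$$\big||A\cap V_t|-\rho_t|A|\big|\le2c\sqrt n\le K/200\qquad(A\in\mathcal A,\ t=0,1,2), \tag{8}$$
where $(\rho_0,\rho_1,\rho_2)=(\frac12,\frac14,\frac14)$. In particular, all three parts are balanced.

**Two cycles.** For $t=1,2$, partition $V_t$ into paths by Lemma 6. At least half of them are good, so they can be ordered cyclically with a good path among every two consecutive paths.

By $(*)$, the end $x$ of each path and the start $y$ of the next form a heavy pair. By (5) applied to $V_0$,
$$|N^+(x)\cap N^-(y)\cap V_0|\ge K/5\ge 8h.$$
There are at most $8h$ such pairs in total, so we can join them through distinct vertices of $V_0$. We obtain disjoint cycles $C_1$ and $C_2$, where $C_t$ consists of $V_t$ and at most $4h$ vertices of $V_0$.

Say that an arc $vv'$ *serves* the pair $(x,y)$ if $vy$ and $xv'$ are arcs of $D$. For every heavy pair $(x,y)$ and each $t\in\{1,2\}$, the number of arcs of $C_t$ serving $(x,y)$ is at least
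$$d^+_{V_t}(x)+d^-_{V_t}(y)-|V(C_t)|\ge K/5-4h\ge4h. \tag{9}$$

**The remaining vertices.** The set $W=V\setminus V(C_1\cup C_2)$ is obtained from $V_0$ by deleting at most $8h\le K/200$ vertices. By (8), it is balanced. Partition it into paths by Lemma 6.

There are at least two paths, and at least half are good. So we can choose distinct paths $P_1,\dots,P_q,Q_1,\dots,Q_q$ of this partition, with $q\ge1$, such that every path other than $P_1,\dots,P_q$ is good.

**Using $C_1$ to move every end into $X$.** By $(*)$, each pair (end of $P_i$, start of $Q_i$) is heavy. By (9), we can choose distinct arcs $v_iv_i'$ of $C_1$ serving these pairs. For each $i$, delete $v_iv'_i$, and add the arc from the end of $P_i$ to $v_i'$ and the arc from $v_i$ to the start of $Q_i$.

The deletions cut $C_1$ into $q$ segments, each running from some $v_i'$ to some $v_j$. That segment is now preceded by $P_i$ and followed by $Q_j$. Each $P_i$ and each $Q_j$ is used exactly once.

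Together with the unused good paths, these paths partition $V\setminus V(C_2)$. There are at most $4h$ of them, and each has its start outside $T$ and its end in $X$.

**Inserting the paths into $C_2$.** If one of these paths has start $y$ and end $x$, then $(x,y)$ is heavy by Lemma 5. By (9), we can assign to each path its own arc $vv'$ of $C_2$ serving $(x,y)$. Replace $vv'$ by the arc $vy$, the path, and the arc $xv'$. Doing this for every path gives a Hamilton cycle of $D$. ∎

## 5. Concluding remarks

**Matchings in Hamilton cycles.** Theorem 3 has an equivalent form in the bipartite setting of [14]. Let $G$ be a bipartite graph with two parts of size $n$, whose degree sequences are $a_1\le\dots\le a_n$ and $b_1\le\dots\le b_n$. Let $K$ be an integer with $C\sqrt n\le K\le n/2$. Suppose that $a_i>i+K$ or $b_j>j+K$ whenever $i,j\ge1$ and $i+j=n-K$. Then every perfect matching of $G$ lies in a Hamilton cycle.

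To see this, orient all edges from the first part to the second and contract the matching. The resulting digraph has $d_i^+=a_i-1$ and $d_j^-=b_j-1$, so it satisfies $(\mathrm N_K)$.

**What remains open.** We do not claim that $\sqrt n$ is the optimal error term. We do not know whether $(\mathrm N_K)$ implies Hamiltonicity for some constant $K$. Theorem 3 also does not include the cap at $n/2$ obtained in [2] for linear $K$. Finally, Nash-Williams' weaker conjecture, the exact directed analogue of Pósa's theorem (see [7]), remains open, since our counterexamples do not satisfy its hypothesis.
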